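\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\nuA}{\nu_z^{\mathrm{A}}}
\newcommand{\nuB}{\nu_z^{\mathrm{B}}}

\title{Key Agreement from Random Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In an \emph{$(n,\rho)$-protocol}, two parties make $n$ oracle queries each, talk over a public channel, and output the same key with probability at least $\rho$. We prove that Merkle's puzzles are optimal when the oracle is a random permutation. In particular, every $(n,\rho)$-protocol admits an eavesdropper who makes $O(n^2/\delta^2)$ queries and finds the key with probability at least $\rho-\delta$. For fixed $\delta$, the best previous bound for general protocols was $O(n^4)$. Our bound also holds for ideal ciphers of every block length. The proof combines the heavy-query attack of Barak and Mahmoody with a weighted count of executions in which the oracle may repeat its values.
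\end{abstract}

\maketitle

\section{Introduction}

A \emph{key agreement protocol} is a pair of randomized algorithms, Alice and Bob, who query a common oracle, exchange messages over a public channel, and each output a key. We call it an \emph{$(n,\rho)$-protocol} if each party makes at most $n$ queries and the two keys are equal with probability at least $\rho$. An \emph{eavesdropper}, Eve, reads the messages and has access to the same oracle. Her computation is unrestricted, and only her queries are counted. The basic limit on the security of such protocols is the following.

\begin{theorem}[Barak and Mahmoody \cite{BM09,BM17}]\label{thm:BM}
Suppose that the answers of the oracle to distinct queries are independent. For every $(n,\rho)$-protocol and every $\delta>0$, some eavesdropper makes $O(n^2/\delta^2)$ queries and outputs Bob's key with probability at least $\rho-\delta$.
\end{theorem}

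\noindent Quadratic security is achieved by \emph{Merkle's puzzles} \cite{Merkle}. Let $\pi$ be a random permutation of $n^2$ points. Alice and Bob each evaluate $\pi$ at $n$ random points and publish the images. With constant probability some image is on both lists, and its preimage is the key. Eve needs $\Omega(n^2)$ queries to find it with constant probability.

In this work we study the oracle of this example, a uniformly random permutation. It is the standard model of a one-way permutation. Its answers are not independent, so Theorem~\ref{thm:BM} does not apply to it. The usual remedy is the \emph{switching lemma} (see \cite{BR06}, for example).

\begin{lemma}\label{lem:switch}
An algorithm that makes $m$ queries distinguishes a random permutation of $N$ points from a random function on $N$ points with advantage at most $m^2/(2N)$.
\end{lemma}

\noindent Fix $\delta$ and take $m$ of order $n^2$. The lemma transfers Theorem~\ref{thm:BM} to permutations of at least $Cn^4$ points, and Eve can read a smaller permutation in full. This gives an attack with $O(n^4)$ queries. The loss comes from the range $n^2\ll N\ll n^4$, in which the honest parties cannot tell a permutation from a function but Eve can.

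The proof of Theorem~\ref{thm:BM} meets an obstacle as well. When answers are independent, the two parties are correlated only through inputs that both may have queried, and Eve removes this correlation by querying the likely inputs. A permutation also forbids Alice and Bob to receive the same \emph{output} at different inputs. The messages can single out particular outputs, and Eve has no way to query an output.

\subsection{Attacks on Key Agreement}
Impagliazzo and Rudich \cite{IR89} gave the first general attack, in order to separate key agreement from one-way permutations. They asked whether the number of queries can be reduced to $O(n^2)$, and attributed the question to Merkle. For constant error, the known bounds on Eve's queries are as follows:
\begin{itemize}
\item $\widetilde O(n^6)$ for random functions, and $\widetilde O(n^{12})$ for random permutations by switching \cite{IR89};
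\item $O(n^2)$ for random functions, and hence $O(n^4)$ for random permutations \cite{BM09,BM17};
\item $O(n^2)$ by a simpler argument, if the keys always agree \cite{BKSY}; and
\item $O(n^2)$ for random permutations, with constant success probability, if each party sends a single message \cite{Sot}.
\end{itemize}
The first preprint of \cite{BM09} announced a quadratic bound for random permutations too. That version had an error, and its authors withdrew the extension when they replaced the proof. To our knowledge, $O(n^4)$ has remained the best bound for general protocols. An ideal cipher can be built from a random function \cite{CHKPST}, but this also loses a polynomial factor, and it requires long blocks.

The attack of Barak and Mahmoody makes the views of the two parties nearly independent given the view of Eve. This stronger statement was put to use in \cite{DLMM,HOZ}, and we prove our result in the same form.

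\subsection{Main Results}
A \emph{permutation oracle} is a finite family $(\pi_i)_{i\in I}$ of independent uniformly random permutations, where $\pi_i$ acts on $N_i$ points and is declared either \emph{one-way} or \emph{two-way}. Everyone may ask for $\pi_i(x)$. If $\pi_i$ is two-way, then everyone may also ask for $\pi_i^{-1}(y)$. For instance, an \emph{ideal cipher} has one two-way permutation for each cipher key.

Our question is the following: \emph{can a random permutation give more than quadratic security?} The answer is no, for any number of rounds and any amount of communication.\footnote{The constants in our statements are chosen for convenience.}

\begin{theorem}\label{thm:main}
Let $0<\delta\le1$, and consider an $(n,\rho)$-protocol relative to a permutation oracle. Let $R$ be the sum of the $N_i$ over all one-way $\pi_i$ with $N_i<2^{20}n^2/\delta^2$. Then there is an eavesdropper who makes at most
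\[
2^{19}n^2/\delta^2+R
\]
queries and has the following properties.
\begin{enumerate}[(i)]
\item The joint law of the three final views is within total variation distance $\delta/2$ of a law under which the views of Alice and Bob are conditionally independent given the view of Eve.
\item She outputs Bob's key with probability at least $\rho-\delta$.
\end{enumerate}
\end{theorem}

\noindent In the standard models the term $R$ is absorbed by the first term, and we record these cases on their own.

\begin{theorem}\label{thm:models}
Let the oracle be one of the following:
\begin{enumerate}[(a)]
\item a random permutation of a finite set, or an independent random permutation of $\{0,1\}^\kappa$ for each length $\kappa$, without inverse queries;
\item an ideal cipher with arbitrary key and block lengths;
\item a uniformly random injection between two finite sets, or a uniformly random function with prescribed preimage sizes.
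\end{enumerate}
For every $(n,\rho)$-protocol and every $0<\delta\le1$, some eavesdropper makes at most $2^{22}n^2/\delta^2$ queries and outputs Bob's key with probability at least $\rho-\delta$.
\end{theorem}

By Merkle's puzzles, the order $n^2$ in (a) is best possible.

From \cite{BM09,BM17} we take the strategy of asking likely queries, the description of the possible pairs of views by a bipartite graph, and a lemma on the degrees of that graph (Lemma~\ref{lem:dense}). The main new ingredient is the treatment of outputs. Our eavesdropper does not use the true conditional distribution of the views. She uses a product weight that also counts impossible pairs, in which Alice and Bob hold the same output at different inputs. In Section~\ref{sec:weight} we bound the total weight by realizing every pair, possible or not, as an execution with a relaxed oracle.

\section{Notation and Background}\label{sec:notation}

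Write $(N)_k=N(N-1)\cdots(N-k+1)$, with $(N)_0=1$. We fix $n\ge1$ and $0<\delta\le1$, and set
\[
\eps=\frac{\delta}{200},\qquad \gamma=\frac{\eps}{n},\qquad q=\left\lceil\frac{4n^2}{\eps^2}\right\rceil\le\frac{2^{18}n^2}{\delta^2}.
\]
Until Section~\ref{sec:proof} we assume that
\begin{equation}\label{eq:large}
N_i\ge4q\quad\text{for every one-way }\pi_i .
\end{equation}

An \emph{edge} is a triple $(i,x,y)$, where the \emph{input} $x$ and the \emph{output} $y$ lie in the domain of $\pi_i$. The oracle \emph{contains} this edge if $\pi_i(x)=y$. For a set $F$ of edges, $F_i$ denotes the set of those with first entry $i$. We call $F$ a \emph{matching} if no two edges of the same $F_i$ share an input or an output. The oracle contains a given matching $F$ with probability $\prod_i 1/(N_i)_{|F_i|}$.

We write $(i,+,x)$ for a forward query and $(i,-,y)$ for an inverse query. The \emph{ports} of the edge $(i,x,y)$ are the query $(i,+,x)$ and, if $\pi_i$ is two-way, the query $(i,-,y)$. A port of a set of edges is a port of one of its members. The answer to a query $u$ is thus the unique edge of the oracle that has $u$ as a port.

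As usual, the parties toss finitely many independent coins, the number of rounds is bounded, and only finitely many permutations are within reach of the protocol. We divide the protocol into a fixed sequence of \emph{steps}. Each round becomes $n$ query steps of the active party followed by a message step, and each party has $n$ more query steps at the end. In a query step the party either asks one query or passes, depending on its view. We extend the two programs arbitrarily to impossible sequences of answers and messages, subject to the bound of $n$ queries each.

It is convenient to let Eve act between the steps. Since she sends no messages, she can equally well do the same work after the protocol has ended. Her \emph{view} $z$ consists of the number of completed steps, the messages so far, and her own queries and answers. Let $e=e(z)$ be the set of edges that she has received, and put $M_i=N_i-|e_i|$.

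A view $a$ of Alice consists of her coins, the answers that she has received, and the messages. It is \emph{admissible} for $z$ if both of the following hold:
\begin{itemize}
\item her program produces $a$ in the number of steps recorded in $z$, with exactly the messages recorded in $z$;
\item her edges, together with $e$, form a matching.
\end{itemize}
Let $p(a)$ be the probability of her coins, and let $A$ be the set of her edges that are not in $e$. We define admissible views $b$ of Bob, the number $p(b)$ and the set $B$ in the same way. We call $A$ and $B$ the sets of \emph{private} edges. A triple $(a,b,z)$ is a \emph{state}, and $P(a,b,z)$ is the probability that the real execution passes through it.

For admissible $a$ and $b$, define the \emph{weight}
\begin{equation}\label{eq:W}
W(a,b,z)=p(a)\,p(b)\prod_{i}\frac{1}{(N_i)_{|e_i|}\,(M_i)_{|A_i|}\,(M_i)_{|B_i|}} .
\end{equation}
For fixed $z$, this is a function of $a$ times a function of $b$.

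Two parties who read disjoint parts of a short permutation learn something about each other's answers. We measure this effect by the \emph{load}
\[
L(A,B)=\sum_i\frac{|A_i|\,|B_i|}{N_i}.
\]

\begin{defi}[separated]
A pair $(a,b)$ of admissible views is \emph{separated} at $z$ if $A$ and $B$ have no common port and $L(A,B)\le1/8$.
\end{defi}

An output of a one-way permutation is not a port. A separated pair may therefore have the same output in $A_i$ and in $B_i$. Such a pair has positive weight, although it never occurs in a real execution.

Let $W(z)$ be the sum of $W(a,b,z)$ over all separated pairs. If $W(z)>0$, let $\nu_z(a,b)=W(a,b,z)/W(z)$ for separated pairs, and let $\nu_z(a,b)=0$ for all other pairs. This is a probability distribution, and we denote its marginals by $\nuA$ and $\nuB$. A query $u$ is \emph{heavy} at $z$ if
\[
\nu_z\bigl(u\text{ is a port of }A\cup B\bigr)>\gamma .
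\]

We can now describe the eavesdropper. Before each step, and after the last one, she repeatedly applies the first of the following rules whose condition holds.
\begin{enumerate}[(E1)]
\item If she knows more than half, but not all, of the edges of some $\pi_i$, she asks for the first unknown edge of $\pi_i$.
\item If $W(z)=0$, or if some query is heavy and she has already used (E3) $q$ times, she \emph{gives up} and makes no further queries.
\item If some query is heavy, she asks the first such query.
\item Otherwise she lets the protocol proceed.
\end{enumerate}
From now on we consider only views $z$ that are consistent with these rules. A view at which (E2), (E3) or (E4) is applied is a \emph{checkpoint}. A checkpoint is \emph{light} if (E4) is applied, and it is \emph{final} if it is light and all steps have been completed.

Rule (E1) is applied to $\pi_i$ only after more than $N_i/2$ heavy queries to $\pi_i$. Hence Eve makes at most $2q$ queries. By \eqref{eq:large}, rule (E1) is never applied to a one-way permutation, so
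\begin{equation}\label{eq:Mlarge}
M_i\ge N_i-q\ge 3N_i/4\quad\text{for every one-way }\pi_i .
\end{equation}

The weights bound the real probabilities from above.

\begin{lemma}\label{lem:PW}
If $z$ is a checkpoint and $(a,b)$ is separated at $z$, then
\[
P(a,b,z)\le\bigl(1+4L(A,B)\bigr)\,W(a,b,z)\le\tfrac32\,W(a,b,z).
\]
\end{lemma}

\begin{proof}
We may assume that $P(a,b,z)>0$. The sets $e$, $A$ and $B$ are disjoint, and the state occurs only if the coins are those of $a$ and $b$ and the oracle contains $e\cup A\cup B$. In particular this union is a matching, and
\[
P(a,b,z)\le p(a)\,p(b)\prod_i\frac1{(N_i)_{|e_i|+|A_i|+|B_i|}}.
\]
Dividing by \eqref{eq:W} gives
\[
\frac{P(a,b,z)}{W(a,b,z)}\le\prod_i\frac{(M_i)_{|B_i|}}{(M_i-|A_i|)_{|B_i|}}
=\prod_i\prod_{j=0}^{|B_i|-1}\left(1+\frac{|A_i|}{M_i-|A_i|-j}\right).
\]
Only those $i$ with $A_i$ and $B_i$ both non-empty contribute. For such an $i$, Eve does not know all of $\pi_i$, so $M_i\ge N_i/2$ because $z$ is a checkpoint. Moreover,
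\[
|A_i|+j\le|A_i|+|B_i|-1\le|A_i|\,|B_i|\le N_i/8 .
\]
Each denominator is therefore at least $3N_i/8$, and the product is at most $\exp(8L/3)$, where $L=L(A,B)$. Finally, $\exp(8L/3)\le1+4L\le3/2$ for $0\le L\le1/8$.
\end{proof}

\section{An Upper Bound on the Total Weight}\label{sec:weight}

Because of the impossible pairs, it is not clear that the weights sum to anything close to $1$. Such a pair could lead to messages that no real execution produces, and Eve's queries change the normalization in \eqref{eq:W}. This section shows that the weights nevertheless behave like probabilities.

\begin{proposition}\label{prop:total}
The following bounds hold.
\begin{enumerate}[(i)]
\item Summing over the final checkpoints $z$,
\[
\sum_z W(z)\le1+\eps .
\]
\item Summing over the checkpoints $z$ at which Eve asks a heavy query,
\[
\sum_z W(z)\le\frac{2n(1+\eps)}{\gamma}.
\]
\item Summing over the light checkpoints $z$ with $W(z)>0$ that are followed by a query step,
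\[
\sum_z W(z)\,\nu_z(\text{the active party does not pass})\le2n(1+\eps).
\]
\end{enumerate}
\end{proposition}

To prove this, we run Alice, Bob and Eve against a \emph{relaxed oracle}. It keeps a table of the edges that it has handed out. If a query is a port of an edge in the table, then that edge is returned. Otherwise the query is \emph{fresh}, and the execution branches. Suppose that the fresh query is $(i,+,x)$, and that $r$ distinct outputs of $\pi_i$ occur in the table. Note that $r<N_i$. There are two kinds of branches, and in each of them an edge $(i,x,y)$ is returned and added to the table.
\begin{enumerate}[(R1)]
\item For each of the $N_i-r$ unused outputs $y$ there is a branch with factor $1/(N_i-r)$.
\item Suppose that $\pi_i$ is one-way and that the query comes from Alice or Bob. Then for each $y$ that either of them has already received as an output of $\pi_i$ there is a branch with factor $2/N_i$.
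\end{enumerate}
A fresh inverse query is treated as in (R1), with inputs and outputs exchanged. The part of the table that belongs to a two-way permutation is always a matching, so no query is a port of two edges in the table. If Eve receives the same output twice, then no view is admissible and she gives up.

The \emph{mass} of a partial or complete relaxed execution is the probability of the coins times the product of the factors along it. Let $Q(a,b,z)$ be the total mass of the complete relaxed executions that pass through the state $(a,b,z)$.

\begin{lemma}\label{lem:mass}
The complete relaxed executions have total mass at most $1+\eps$.
\end{lemma}

\begin{proof}
At any fresh query, the factors in (R1) sum to $1$. The branches in (R2) occur only at queries of Alice and Bob. There are at most $2n$ of them at such a query, so by \eqref{eq:large} their factors sum to at most $2n\cdot2/(4q)=n/q$. Every execution has at most $2n$ queries of Alice and Bob. By induction from the leaves of the finite tree of executions, the total mass is at most
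\[
(1+n/q)^{2n}\le\exp(2n^2/q)\le\exp(\eps^2/2)\le1+\eps .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:WQ}
If $z$ is a checkpoint and $(a,b)$ is separated at $z$, then $W(a,b,z)\le Q(a,b,z)$.
\end{lemma}

\begin{proof}
Let $F=e\cup A\cup B$. Both $e\cup A$ and $e\cup B$ are matchings, and $A$ and $B$ have no common port. Hence no query is a port of two edges of $F$. Run the three programs with the coins of $a$ and $b$, and answer every query from $F$. Since $a$ and $b$ are admissible and $z$ is consistent with Eve's rules, induction on the moves shows that this run reaches the state $(a,b,z)$. It hands out exactly the edges of $F$.

We claim that this run is a partial relaxed execution. No two edges of $F_i$ share an input. If two of them share an output, then $\pi_i$ is one-way, one of them lies in $A_i$, the other lies in $B_i$, and no third edge has this output. Neither of the two lies in $e$, so both were handed to the parties, and the later one is a branch of type (R2). Every other fresh answer is of type (R1). This proves the claim.

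Let $j_i$ be the number of outputs common to $A_i$ and $B_i$. The factors of type (R1) for $\pi_i$ are $1/N_i,\,1/(N_i-1),\dots$, whoever asks the queries. The mass of the partial execution is therefore
\begin{equation}\label{eq:mass}
p(a)\,p(b)\prod_i\frac{(2/N_i)^{j_i}}{(N_i)_{|e_i|}\,(M_i)_{|A_i|}\,(M_i-|A_i|)_{|B_i|-j_i}} .
\end{equation}
If $j_i>0$, then $\pi_i$ is one-way, and $M_i-j_i\ge N_i/2$ by \eqref{eq:Mlarge} and the bounds $j_i\le n\le N_i/4$. Since also $j_i\le|A_i|$, for every $i$ we have
\[
(M_i)_{|B_i|}=(M_i)_{j_i}\,(M_i-j_i)_{|B_i|-j_i}\ge(N_i/2)^{j_i}\,(M_i-|A_i|)_{|B_i|-j_i}.
\]
Thus \eqref{eq:mass} is at least $W(a,b,z)$. At every later branching the factors sum to at least $1$, so $Q(a,b,z)$ is at least \eqref{eq:mass}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:total}]
Let $\mathcal S$ be a set of states $(a,b,z)$ with $z$ a checkpoint and $(a,b)$ separated. If every relaxed execution passes through at most $k$ members of $\mathcal S$, then Lemmas~\ref{lem:mass} and~\ref{lem:WQ} give
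\begin{equation}\label{eq:count}
\sum_{(a,b,z)\in\mathcal S}W(a,b,z)\le k(1+\eps).
\end{equation}
For (i), let $\mathcal S$ consist of the separated states with $z$ final, and take $k=1$. For (iii), let $\mathcal S$ consist of the separated states with $z$ light in which the next step is a query step and the active party does not pass, and take $k=2n$.

For (ii), let $\mathcal S$ consist of the separated states in which Eve asks a heavy query and this query is a port of $A\cup B$. Each such query puts an edge of Alice or Bob into $e$, where it stays. The parties receive at most $2n$ edges, so again we may take $k=2n$. By the definition of a heavy query, the left side of \eqref{eq:count} is at least $\gamma\sum_zW(z)$.
\end{proof}

\section{Light Checkpoints have Product Properties}\label{sec:product}

In this section we show that $\nu_z$ is nearly a product distribution when no query is heavy. The next lemma is a weighted form of the degree lemma of Barak and Mahmoody \cite{BM09,BM17}, and we include their argument for completeness.

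\begin{lemma}\label{lem:dense}
Let $G$ be a finite bipartite graph with at least one edge, and let $\alpha$ and $\beta$ be positive weights on its two sides. Let $\nu$ be the distribution on the edges $ab$ of $G$ that is proportional to $\alpha(a)\beta(b)$, and let $\nu_1$ and $\nu_2$ be its marginals. Let $\theta<1/2$, and suppose that the non-neighbors of each vertex on the opposite side have marginal probability at most $\theta$. Then for all $a$ and $b$,
\[
\nu(a,b)\le(1-2\theta)^{-2}\,\nu_1(a)\,\nu_2(b).
\]
\end{lemma}

\begin{proof}
Delete the isolated vertices, and scale $\alpha$ and $\beta$ to have sum $1$. Let $d(v)$ be the total weight of the neighbors of a vertex $v$, and let $Z\le1$ be the sum of $\alpha(a)\beta(b)$ over the edges. Then $\nu_1(a)=\alpha(a)d(a)/Z$ and $\nu_2(b)=\beta(b)d(b)/Z$.

Let $m>0$ be the least value of $d$ on either side. By symmetry we may assume that $m=d(a_0)$ for a vertex $a_0$ of the first side. The hypothesis for $a_0$ gives
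\[
(1-\theta)Z\le\sum_{b\sim a_0}\beta(b)d(b)\le m
\quad\text{and}\quad
\theta Z\ge\sum_{b\not\sim a_0}\beta(b)d(b)\ge(1-m)m .
\]
Hence $1-m\le\theta Z/m\le\theta/(1-\theta)\le2\theta$. For every edge $ab$ we now have
\[
\frac{\nu(a,b)}{\nu_1(a)\nu_2(b)}=\frac{Z}{d(a)d(b)}\le\frac1{m^2}\le(1-2\theta)^{-2}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:product}
Let $z$ be a light checkpoint. For every query $u$ and every $i$,
\begin{equation}\label{eq:light}
\nuB(u\text{ is a port of }B)\le\gamma
\qquad\text{and}\qquad
\E_{\nuB}|B_i|\le\gamma N_i ,
\end{equation}
and the same holds for $A$ under $\nuA$. Moreover,
\begin{equation}\label{eq:product}
\nu_z\le(1+50\eps)\,\nuA\times\nuB\le\tfrac54\,\nuA\times\nuB .
\end{equation}
\end{cor}

\begin{proof}
The first inequality in \eqref{eq:light} holds because no query is heavy. Summing it over the $N_i$ forward queries to $\pi_i$ gives the second.

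Fix an admissible $a$, and draw $b$ from $\nuB$. The set $A$ has at most $2n$ ports, so $A$ and $B$ share a port with probability at most $2n\gamma=2\eps$. Also,
\begin{equation}\label{eq:load}
\E_{\nuB}L(A,B)\le\gamma\sum_i|A_i|\le\eps ,
\end{equation}
so $L(A,B)>1/8$ with probability at most $8\eps$. Thus $(a,b)$ fails to be separated with probability at most $10\eps$, and the same is true with the parties exchanged.

Since \eqref{eq:W} is a product for fixed $z$, Lemma~\ref{lem:dense} applies to the graph of separated pairs with $\theta=10\eps$. As $\eps\le1/200$, we have $(1-20\eps)^{-2}\le1+50\eps\le5/4$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:models}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Eve begins by reading every one-way $\pi_i$ with $N_i<2^{20}n^2/\delta^2$, which takes $R$ queries. We condition on these permutations and build them into the programs of the parties. It is enough to prove (i) for each outcome of this conditioning, since the outcome is part of Eve's view. The remaining oracle satisfies \eqref{eq:large}. Eve now follows the rules of Section~\ref{sec:notation}, and makes at most $2q\le2^{19}n^2/\delta^2$ further queries.

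Consider the real execution, in which the actual views are always admissible. Let $\mathcal B_1$ be the event that the actual pair of views is not separated at some checkpoint. Let $\mathcal B_2$ be the event that $\mathcal B_1$ does not occur but Eve gives up.

First we bound the probability of $\mathcal B_1$. Consider a query step that starts from a light checkpoint at which the actual pair is separated. If Alice asks a query $u$ to $\pi_i$ in this step, we give the step the \emph{charge}
\[
\mathbf 1[u\text{ is a port of }B]+8|B_i|/N_i .
\]
Queries of Bob are charged symmetrically, and all other steps have charge $0$.

We claim that on $\mathcal B_1$ the total charge is at least $1$. Initially $A=B=\emptyset$. Messages do not change $A$ or $B$, and Eve's queries only delete edges from them. So the first checkpoint at which the pair is not separated comes directly after a query step, say one of Alice. If $A$ and $B$ now share a port, then her new edge lies in $B$, because two edges of the oracle with a common port are equal. In this case her query was a port of $B$, and the step has charge at least $1$. Otherwise the load now exceeds $1/8$. Up to this time the load has increased only in query steps, and by at most one eighth of the charge in each. This proves the claim.

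By \eqref{eq:light}, a query of Alice has expected charge at most $9\gamma$ when $b$ is drawn independently from $\nuB$, and likewise for Bob. We apply Lemma~\ref{lem:PW}, then \eqref{eq:product}, and then Proposition~\ref{prop:total}(iii), summing over the same checkpoints as there. The expected total charge is at most
\[
\frac32\cdot\frac54\cdot9\gamma\sum_zW(z)\,\nu_z(\text{the active party does not pass})
\le\frac{135}{8}\,\gamma\cdot2n(1+\eps)\le34\eps .
\]
By Markov's inequality, $\Pr[\mathcal B_1]\le34\eps$.

Next we bound the probability of $\mathcal B_2$. On this event $W(z)>0$ at every checkpoint. Eve therefore gives up only after $q$ heavy queries, each asked while the actual pair was separated. By Lemma~\ref{lem:PW} and Proposition~\ref{prop:total}(ii),
\[
q\Pr[\mathcal B_2]\le\frac32\cdot\frac{2n(1+\eps)}{\gamma}\le\frac{4n^2}{\eps},
\]
and so $\Pr[\mathcal B_2]\le\eps$. Hence, with probability at least $1-35\eps$, the real execution ends at a final checkpoint with a separated pair.

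Now we prove (i). From here on $P$ denotes the law of the three views at the end of the execution. Define a measure $P'$ by
\[
P'(a,b,z)=W(z)\,\nuA(a)\,\nuB(b)
\]
for final $z$, and by $P'=0$ elsewhere. By Proposition~\ref{prop:total}(i), its total mass $s$ is at most $1+\eps$. If $z$ is final and $(a,b)$ is separated, then Lemma~\ref{lem:PW} and \eqref{eq:product} give
\[
P(a,b,z)\le(1+50\eps)P'(a,b,z)+5L(A,B)\,P'(a,b,z).
\]
By \eqref{eq:load}, the sum of $L(A,B)P'(a,b,z)$ over all states is at most $\eps s$. Writing $t_+=\max(t,0)$, we obtain
\[
\sum(P-P')_+\le35\eps+55\eps(1+\eps)\le91\eps .
\]
In particular $s>0$. Let $P^*=P'/s$. Then $\sum(P'-P^*)_+\le\eps$, so the total variation distance between $P$ and $P^*$ is
\[
\sum(P-P^*)_+\le92\eps\le\delta/2 .
\]
Under $P^*$ the views $a$ and $b$ are independent given $z$. This proves (i).

For (ii), let $P^*$ be any law as in (i). Given her view $z$, Eve draws a view $a'$ of Alice from the conditional law of $a$ under $P^*$, and outputs the key determined by $a'$. If $P^*(z)=0$, her output is arbitrary. Under $P^*$, the pairs $(a',b)$ and $(a,b)$ have the same law, so she finds Bob's key with probability at least $\rho-\delta/2$. Passing from $P^*$ back to $P$ costs at most another $\delta/2$.
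\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:models}]
In case (a) we have $R<2^{21}n^2/\delta^2$, by summing a geometric series. In case (b) we have $R=0$. Both cases follow from Theorem~\ref{thm:main}.

In case (c), the oracle has the law of $g\circ\pi$ restricted to a set $X$, where $\pi$ is a random permutation of $N$ points and $g$ and $X$ are fixed. For an injection $g$ is the identity, and for prescribed preimage sizes $X$ is the whole domain. If $N<2^{20}n^2/\delta^2$, then Eve reads the whole oracle, and we apply Theorem~\ref{thm:main} to the remaining protocol, which makes no queries.

Otherwise, regard the protocol as one that uses the one-way permutation $\pi$, asks only about points of $X$, and applies $g$ to each answer. The eavesdropper of Theorem~\ref{thm:main} asks only heavy queries, and these lie in $X$. She can simulate their answers. On receiving $\sigma=g(\pi(x))$, she draws an element of $g^{-1}(\sigma)$ uniformly among those that she has not drawn before. Given $g\circ\pi$, the permutation $\pi$ is uniform among the compatible ones and independent of the views of the parties. The simulated answers therefore have the correct joint law with those views.
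\end{proof}

\section{Open Problems}

\subsection{Many Short One-Way Permutations}
Theorem~\ref{thm:main} places no restriction on two-way permutations, or on the number of long one-way permutations. It does not give a quadratic bound when there are very many short one-way permutations, as for an ideal cipher with long keys, short blocks and no decryption queries. Our proof needs \eqref{eq:large} in Section~\ref{sec:weight}. For one-way permutations of $N\ll n^2$ points, the argument of Lemma~\ref{lem:mass} bounds the total mass only by $\exp(O(n^2/N))$. We expect that the restriction can be removed, possibly with a different eavesdropper.

\begin{conj}
Relative to any permutation oracle, every $(n,\rho)$-protocol admits an eavesdropper who makes $O_\delta(n^2)$ queries and outputs Bob's key with probability at least $\rho-\delta$.
\end{conj}

\subsection{Other Directions}
It would be interesting to treat other oracles with weakly dependent answers, such as a random cyclic permutation or the parent function of a random labelled tree. More generally, suppose that no algorithm with $O(n)$ queries can distinguish an oracle from a random function. Must every $(n,\rho)$-protocol relative to this oracle admit an attack with $O_\delta(n^2)$ queries? We do not know the answer even when the values of the oracle are $Cn$-wise independent and uniform for a large constant $C$.

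\begin{thebibliography}{10}

\bibitem{BM09}
B.~Barak and M.~Mahmoody-Ghidary.
\newblock Merkle puzzles are optimal --- an $O(n^2)$-query attack on any key exchange from a random oracle.
\newblock In {\em CRYPTO 2009}, pages 374--390. Springer, 2009.

\bibitem{BM17}
B.~Barak and M.~Mahmoody.
\newblock Merkle's key agreement protocol is optimal: An $O(n^2)$ attack on any key agreement from random oracles.
\newblock {\em J. Cryptology}, 30:699--734, 2017. arXiv:0801.3669.

\bibitem{BR06}
M.~Bellare and P.~Rogaway.
\newblock The security of triple encryption and a framework for code-based game-playing proofs.
\newblock In {\em EUROCRYPT 2006}. Springer, 2006.

\bibitem{BKSY}
Z.~Brakerski, J.~Katz, G.~Segev, and A.~Yerukhimovich.
\newblock Limits on the power of zero-knowledge proofs in cryptographic constructions.
\newblock In {\em TCC 2011}. Springer, 2011.

\bibitem{CHKPST}
J.-S. Coron, T.~Holenstein, R.~K\"unzler, J.~Patarin, Y.~Seurin, and S.~Tessaro.
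\newblock How to build an ideal cipher: The indifferentiability of the Feistel construction.
\newblock {\em J. Cryptology}, 29:61--114, 2016.

\bibitem{DLMM}
D.~Dachman-Soled, Y.~Lindell, M.~Mahmoody, and T.~Malkin.
\newblock On the black-box complexity of optimally-fair coin tossing.
\newblock In {\em TCC 2011}. Springer, 2011.

\bibitem{HOZ}
I.~Haitner, E.~Omri, and H.~Zarosim.
\newblock Limits on the usefulness of random oracles.
\newblock {\em J. Cryptology}, 29:283--335, 2016.

\bibitem{IR89}
R.~Impagliazzo and S.~Rudich.
\newblock Limits on the provable consequences of one-way permutations.
\newblock In {\em STOC 1989}, pages 44--61. ACM, 1989.

\bibitem{Merkle}
R.~C. Merkle.
\newblock Secure communications over insecure channels.
\newblock {\em Comm. ACM}, 21:294--299, 1978.

\bibitem{Sot}
M.~Sot\'akov\'a.
\newblock Breaking one-round key-agreement protocols in the random oracle model.
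\newblock arXiv:0801.4714, 2008.

\end{thebibliography}

\end{document}
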